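\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Bethe--Sommerfeld conjecture with non-zero flux]{The Bethe--Sommerfeld conjecture for periodic magnetic fields with non-zero flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of a three-dimensional Schr\"odinger operator with a smooth periodic magnetic field and a continuous periodic electric potential contains a half-line, provided that the mean field is parallel to a lattice vector. This covers every rational flux. Earlier results required the field to be constant or to have zero mean. In dimension two, where constant fields are counterexamples, we obtain the same conclusion for an open dense set of fields of any given rational flux. Both results come from a condition on the averages of the magnetic potential along closed geodesics, which is also necessary for planar fields depending on one variable.
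\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the high-energy spectrum of an electron in a crystal that carries a periodic magnetic field. Let $d\in\{2,3\}$, let $\Gamma\subset\R^d$ be a lattice, and equip $\T=\R^d/\Gamma$ with the Lebesgue measure of mass one. We study the self-adjoint operator
\begin{equation}\label{eq:H}
H=D_A^2+V,\qquad D_A=-i\nabla-A,\qquad\text{on }L^2(\R^d).
\end{equation}
The potential $V$ is real, continuous and $\Gamma$-periodic. The field $B_{jk}=\partial_jA_k-\partial_kA_j$ is real, smooth and $\Gamma$-periodic. We regard $B(x)$ as an antisymmetric bilinear form and write $B_0$ for its mean. After a change of gauge,
\begin{equation}\label{eq:gauge}
A=A_0+a,\qquad A_0(x)\cdot y=\tfrac12B_0(x,y),\qquad a\in C^\infty(\T;\R^d).
\end{equation}
The flux is called \emph{rational} if $B_0(m,m')\in2\pi\Q$ for all $m,m'\in\Gamma$. In that case Floquet--Bloch theory applies and the spectrum $\sigma(H)$ is a locally finite union of bands.

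\begin{definition}
The operator $H$ has the \emph{Bethe--Sommerfeld property} if $[E_0,\infty)\subset\sigma(H)$ for some $E_0\in\R$.
\end{definition}

For rational flux this means that there are finitely many gaps, so the crystal cannot be a band insulator at high Fermi energy.

\medskip
\textbf{Earlier work.} For $A=0$, the conjecture of Bethe and Sommerfeld asserts that this property holds in every dimension $d\ge2$. It was proved for $d=2$ in \cite{PS81,DT82}, for $d=3$ in \cite{Sk85}, for $d\le4$ in \cite{HM98}, and for smooth potentials in all dimensions in \cite{Pa08}. Periodic magnetic \emph{potentials}, which correspond to $B_0=0$, were treated for $d=2$ in \cite{Mo97,Ka04} and in all dimensions by Parnovski and Sobolev \cite{PS10}.

When $B_0\ne0$, the potential $A$ grows linearly and $H$ is no longer a relatively bounded perturbation of the Laplacian. The results we know concern constant fields. In the plane the property fails, since the Landau Hamiltonian has infinitely many gaps. In dimension three, Elton \cite{El04} proved it for a constant field of rational flux and a periodic electric potential. To our knowledge, the case of a non-constant periodic field with non-zero mean has remained open. We settle it in dimension three for all rational fluxes, and we give a geometric criterion in dimension two.

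\subsection{The Magnetic Holonomy Condition}

Call $\ell\in\Gamma$ \emph{central} if $B_0(\ell,m)\in2\pi\Z$ for every $m\in\Gamma$. If the flux is rational, every lattice vector has a central multiple by a positive integer. For central $\ell$, set
\begin{equation}\label{eq:Phi}
\Phi_\ell(x)=B_0(x,\ell)+\int_0^1\ell\cdot a(x+r\ell)\,dr,\qquad c_\ell=\int_\T e^{-i\Phi_\ell(x)}\,dx .
\end{equation}
Modulo $2\pi$, the function $\Phi_\ell$ is defined on $\T$. It is the magnetic phase, or holonomy, acquired along the closed geodesic $x+[0,1]\ell$. We have $\Phi_{j\ell}=j\Phi_\ell$ and
\begin{equation}\label{eq:dPhi}
d\Phi_\ell(x)=\int_0^1B(x+r\ell)(\,\cdot\,,\ell)\,dr .
\end{equation}
In particular $|c_\ell|$ depends only on $B$.

\begin{definition}[\textbf{MHC}]
The field $B$ satisfies the Magnetic Holonomy Condition \textbf{(MHC)} if there is a central $\ell\ne0$ for which no $t\in\R$ solves
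\begin{equation}\label{eq:bad}
c_{j\ell}\,\sin\Big(jt-\frac{(d-1)\pi}4\Big)=0\qquad\text{for all integers }j\ge1 .
\end{equation}
\end{definition}

Let $\mu_\ell$ be the image of the measure of $\T$ under $\Phi_\ell:\T\to\R/2\pi\Z$. Its Fourier coefficients are the numbers $c_{j\ell}$. This gives two ways to check the condition.

\begin{proposition}\label{prop:check}
Let $\ell\ne0$ be central. The system \eqref{eq:bad} has no solution in each of the following cases.
\begin{enumerate}
\item[(i)] The measure $\mu_\ell$ does not have a bounded density.
\item[(ii)] $c_\ell\,c_{2\ell}\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t$ be a solution and put $\theta=4t/(d-1)$. Then $e^{ij\theta}=-1$ whenever $j\neq0$ and $c_{j\ell}\ne0$. This cannot hold for both $j=1$ and $j=2$, which excludes (ii). It also shows that the sum of $\mu_\ell$ and its translate by $\theta$ is a multiple of the Lebesgue measure, which excludes (i).
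\end{proof}

\subsection{Absence of gaps at high energy}

Our general criterion does not involve the electric potential.

\begin{theorem}\label{thm:general}
If $B$ satisfies \textbf{(MHC)}, then $H$ has the Bethe--Sommerfeld property for every continuous periodic $V$.
\end{theorem}

In dimension three the condition holds for a topological reason. This is our main result.

\begin{theorem}\label{thm:3d}
Let $d=3$ and assume that $B_0(\ell,\cdot)=0$ for some $\ell\in\Gamma\setminus\{0\}$, that is, the mean field vector is a real multiple of a lattice vector. Then $H$ has the Bethe--Sommerfeld property. In particular, this holds for every smooth periodic field of rational flux.
\end{theorem}

The strength of the mean field is arbitrary here, so irrational fluxes are allowed. The planar result is as follows.

\begin{theorem}\label{thm:2d}
Let $d=2$ and fix a mean field $B_0$ of rational flux.
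\begin{enumerate}
\item[(i)] If the average of $B_{12}$ along some closed geodesic of $\T$ vanishes, then \textbf{(MHC)} holds.
\item[(ii)] \textbf{(MHC)} holds on an open dense subset of the smooth periodic fields with mean $B_0$.
\end{enumerate}
In both cases $H$ has the Bethe--Sommerfeld property.
\end{theorem}

Thus an arbitrarily small periodic modulation of a constant field can close all but finitely many Landau gaps. Not every modulation does so, and \textbf{(MHC)} is optimal in the following sense.

\begin{theorem}\label{thm:optimal}
Let $d=2$ and $V=0$. Let $B_{12}$ be a smooth $\omega$-periodic function of $x_2$ with mean one, and take $\Gamma=\frac{2\pi}\omega\Z\times\omega\Z$. Then $H$ has the Bethe--Sommerfeld property if and only if \textbf{(MHC)} holds. This class contains non-constant analytic fields for which $H$ has infinitely many gaps.
\end{theorem}

\begin{remark}
We do not treat dimensions $d\ge4$, irrational flux in dimension two, or general mean fields of irrational direction in dimension three. In the last case, Corollary \ref{cor:3d} still shows that the lengths of the gaps tend to zero at high energy.
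\end{remark}

\subsection{The role of the averaged potential and the plan of the proof}

The starting point is an idea of Le Balc'h, Niu and Sun \cite{LNS}, who studied observability for the magnetic Schr\"odinger equation on the two-torus. They showed that a magnetic potential acts on high-frequency waves travelling in a periodic direction through its average along that direction, and that the critical points of this average decide the outcome. When $B_0=0$, their averaged potential is $\Phi_\ell/|\ell|$.

We apply this idea to eigenvalue counting. For central $\ell\neq0$ we introduce a twisted counting function $N_\ell(E)$, which vanishes if $E$ lies in a gap. For rational flux it is a Fourier coefficient of the number of Bloch eigenvalues below $E$, viewed as a function of the quasi-momentum. We show that $N_\ell(\lambda^2)$ oscillates with amplitude proportional to $c_\ell\lambda^{(d-1)/2}$. For a non-zero constant planar field, $\Phi_\ell$ is linear and $c_\ell=0$. Critical points of $\Phi_\ell$ are what prevents this cancellation.

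The main task is to bound the remainder. A wave of frequency $\lambda$ travels a distance of order $\lambda$ before the field can turn it back. A positive commutator argument turns this into a remainder $O(\lambda^{d-2})$, which suffices for $d=2$ (Sections \ref{sec:prop} and \ref{sec:windows}). For $d=3$ this is as large as the main term, and we have to follow the waves during many cyclotron periods. They cross resonant directions on the way, so we only ask for a normal form in the mean square sense. It shows that the velocity along the mean field is almost conserved, and a commutator with the position then improves the remainder to $o(\lambda)$ (Section \ref{sec:normal}). Section \ref{sec:rough} removes the smoothness of $V$, and Section \ref{sec:optimal} proves Theorem \ref{thm:optimal}.

\subsection{Related results}

The use of Fourier coefficients of counting functions goes back to Dahlberg and Trubowitz \cite{DT82}. It was combined with semiclassical analysis in \cite{HM98,Mo97}. Improving spectral remainders by long-time propagation is a classical method, see \cite{Iv98}. Holonomy integrals such as $c_\ell$ occur as wave trace invariants in inverse spectral theory on tori \cite{Gu90}. The non-vanishing of all geodesic averages of the field, which is the negation of the hypothesis of Theorem \ref{thm:2d}(i), is the condition under which Morin and Rivi\`ere \cite{MR} prove quantum unique ergodicity; see \cite{Le26} for a time-dependent version. The gaps in Theorem \ref{thm:optimal} reflect the flat-band condition known in physics for weak magnetic modulations \cite{PV93}.

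\section{Reduction to twisted counting functions}

\subsection{The trace per unit volume}

The magnetic translations
\[
(T_mu)(x)=e^{iA_0(m)\cdot x}u(x-m),\qquad m\in\Gamma,
\]
are unitary and commute with $D_A$ and $H$. They satisfy $T_\ell T_m=e^{iB_0(\ell,m)}T_mT_\ell$. Let $\M$ be the von Neumann algebra of bounded operators commuting with every $T_m$. If $\ell$ is central, then $T_\ell$ lies in the centre of $\M$.

Fix a bounded fundamental cell $\F$ and put
\[
\tau(X)=|\F|^{-1}\Tr(\one_\F X\one_\F).
\]
For $X\in\M$, the operators $\one_{\F+m}X\one_\F$ and $\one_\F X\one_{\F-m}$ have the same Hilbert--Schmidt norm. Summing the squares over $m$ gives $\tau(X^*X)=\tau(XX^*)$. Hence $\tau$ is a normal trace on $\M$, as in \cite{At76}. The norms $\|X\|_r=\tau(|X|^r)^{1/r}$ are invariant under taking adjoints, and
\[
|\tau(X)|\le\|X\|_1,\qquad\|XY\|_1\le\|X\|_2\|Y\|_2,\qquad\|XY\|_r\le\|X\|\,\|Y\|_r .
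\]
For central $\ell$ define
\[
N_\ell(E)=\tau(T_\ell\one_{H\le E}).
\]
The function $N_0$ is the integrated density of states. It is finite, and $|dN_\ell|\le dN_0$ as measures.

\begin{lemma}\label{lem:gap}
If $E\notin\sigma(H)$, then $N_\ell(E)=0$ for every central $\ell\ne0$.
\end{lemma}

\begin{proof}
For $k\in\R^d$, the map $X\mapsto e^{-ik\cdot x}Xe^{ik\cdot x}$ preserves $\M$ and $\tau$. It sends $T_\ell$ to $e^{-ik\cdot\ell}T_\ell$ and $H$ to $H_k=H+2k\cdot D_A+|k|^2$. Therefore
\[
N_\ell(E)=e^{-ik\cdot\ell}\,\tau(T_\ell\one_{H_k\le E}).
\]
Since $E\notin\sigma(H)$, the Riesz formula shows that $\one_{H_k\le E}$ is norm continuous in $k$. For small $k$ it is thus conjugate to $\one_{H\le E}$ by a unitary element of $\M$. This unitary commutes with $T_\ell$, so $N_\ell(E)=e^{-ik\cdot\ell}N_\ell(E)$ for all small $k$.
\end{proof}

\subsection{The asymptotic formula and its consequences}

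Sections \ref{sec:prop} to \ref{sec:rough} prove the following statement.

\begin{proposition}\label{prop:main}
For every central $\ell\ne0$, as $\lambda\to\infty$,
\begin{equation}\label{eq:main}
N_\ell(\lambda^2)=\frac{2c_\ell\,\lambda^{\frac{d-1}2}}{(2\pi|\ell|)^{\frac{d+1}2}}\,\sin\Big(\lambda|\ell|-\frac{(d-1)\pi}4\Big)+o\big(\lambda^{\frac{d-1}2}\big).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:general} from Proposition \ref{prop:main}]
Let $\ell$ be as in \textbf{(MHC)}. Suppose that $\lambda_n\to\infty$ and $\lambda_n^2\notin\sigma(H)$. After extraction, $\lambda_n|\ell|$ converges modulo $2\pi$ to some $t$. Apply Lemma \ref{lem:gap} and \eqref{eq:main} to $j\ell$, for each fixed $j\ge1$. We find that $t$ solves \eqref{eq:bad}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3d}]
The vector $\ell$ is central, and $\Phi_\ell$ is a smooth real-valued function on the two-torus $\R^3/(\Gamma+\R\ell)$. For a critical point $y_0$, let $m(\varepsilon)$ be the area of $\{|\Phi_\ell-\Phi_\ell(y_0)|\le\varepsilon\}$.

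If $y_0$ is degenerate, then $|\Phi_\ell-\Phi_\ell(y_0)|\le C(y_1^2+|y|^3)$ in suitable coordinates centred at $y_0$. Hence $m(\varepsilon)\ge c\varepsilon^{5/6}$ for small $\varepsilon$. If all critical points are non-degenerate, one of them is a saddle, because the Euler characteristic of the torus is zero. In Morse coordinates $\Phi_\ell-\Phi_\ell(y_0)=y_1y_2$, so $m(\varepsilon)\ge c\varepsilon\log(1/\varepsilon)$. In either case $\mu_\ell$ has no bounded density, and Proposition \ref{prop:check} and Theorem \ref{thm:general} apply.

Finally, if the flux is rational, the matrix of $B_0/2\pi$ in a basis of $\Gamma$ is a rational antisymmetric $3\times3$ matrix. Its kernel contains a non-zero integer vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2d}]
(i) Take a central $\ell\ne0$ parallel to the geodesic. The function $\Phi_\ell$ depends on one variable and has a critical point, by \eqref{eq:dPhi}. Thus $\mu_\ell$ gives mass at least $c\varepsilon^{1/2}$ to an interval of length $\varepsilon$, and Proposition \ref{prop:check}(i) applies.

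(ii) Fix a central $\ell\ne0$. The condition $c_\ell c_{2\ell}\ne0$ is open by \eqref{eq:dPhi}. To prove density, take a linear form $y$ with $y(\ell)=0$ and $y(\Gamma)=\Z$. Then $B_0(x,\ell)=2\pi n\,y(x)$ for an integer $n$. Choose a smooth $1$-periodic $f$ with $f(r)=-2\pi nr$ on $[0,3/4]$, and let $a_*=f(y)\ell/|\ell|^2$. For the potential $A_0+a_*$ we have $e^{-i\Phi_\ell}=1$ on three quarters of $\T$, so $|c_\ell|,|c_{2\ell}|\ge1/2$. Given any $a$, the product $c_\ell c_{2\ell}$ computed for $A_0+(1-r)a+ra_*$ is real-analytic in $r$ and non-zero at $r=1$. It is therefore non-zero for arbitrarily small $r$.
\end{proof}

\section{Beginning of the proof of the asymptotic formula}\label{sec:prop}

In Sections \ref{sec:prop} to \ref{sec:normal} we assume that $V$ is smooth.

\subsection{Semiclassical setting}

Let $h=\lambda^{-1}$ and denote by $b^w$ the semiclassical Weyl quantization of $b$. Then
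\[
P:=h^2H=q^w,\qquad q=|p|^2+h^2V(x),\qquad p=\xi-hA(x).
\]
The Hamiltonian vector field $X_q$ of $q$ satisfies
\begin{equation}\label{eq:flow}
X_qx=2p,\qquad X_qp_j=2h\sum_kB_{jk}(x)p_k-h^2\partial_jV .
\end{equation}
By \eqref{eq:gauge}, all derivatives of $p$ of positive order are bounded. Hence $\langle p\rangle$ is an order function with constants independent of $h$, and the calculus of \cite[Chapters 7 and 8]{DS99} applies uniformly.

Let $S$ be the class of symbols whose derivatives of all orders are bounded uniformly in $h$. Let $S_c$ consist of those supported in some set $\{|p|\le C\}$. Besides composition and $L^2$-boundedness, we use three standard facts.
\begin{enumerate}
\item[(a)] For $\varphi\in C_c^\infty(\R)$, the Weyl symbol of $\varphi(P)$ and its derivatives are $O(\langle p\rangle^{-\infty})$. The symbol has an expansion in $h$ with leading term $\varphi(|p|^2)$ and all terms supported in $\{|p|^2\in\supp\varphi\}$. In particular, the kernel of $\varphi(P)$ is $O(h^{-d}\langle(x-y)/h\rangle^{-\infty})$.
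\item[(b)] For $b\in S_c$, we have $\frac ih[P,b^w]=(X_qb)^w+h^2r^w+O(h^\infty)$, where $r\in S_c$ and $\supp r\subset\supp\nabla b$.
\item[(c)] If $b\in S$ and $b\le0$, then $b^w\le Ch^2$. This is the Fefferman--Phong inequality \cite[Theorem 18.6.8]{Ho85}.
\end{enumerate}

For $b\in C_b^\infty(\T\times\R^d)$, let $\Op(b)$ be the Weyl quantization of $b(x,\xi-hA(x))$. Conjugation by $T_m$ translates symbols by $(m,hA_0(m))$, and this leaves $p$ unchanged. Hence $\Op(b)\in\M$.

Given such a $b$, a central $\ell$ (possibly zero) and $\varphi\in C_c^\infty((\frac12,2))$, define
\[
w_{\ell,b}(s)=\tau\big(T_\ell\Op(b)\varphi(P)e^{-isP/h}\big).
\]
Choose $\widetilde\varphi\in C_c^\infty((\frac12,2))$ equal to one near $\supp\varphi$. Then
\begin{equation}\label{eq:w}
w_{\ell,b}(s)=|\F|^{-1}\Tr\Big(\big[\one_\F T_\ell\Op(b)\widetilde\varphi(P)\big]\,e^{-isP/h}\varphi(P)\,\big[\widetilde\varphi(P)\one_\F\big]\Big).
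\end{equation}
By (a), the two bracketed factors have Hilbert--Schmidt norm $O(h^{-d/2})$.

\subsection{Bounded times}

\begin{lemma}\label{lem:short}
Uniformly for $s$ in a bounded interval,
\[
w_{\ell,b}(s)=(2\pi h)^{-d}\int e^{-i(\ell\cdot\xi+s|\xi|^2)/h}\,\alpha(s,\xi;h)\,d\xi+O(h^\infty).
\]
Here $\alpha\sim\sum_jh^j\alpha_j$ is smooth and supported in $\{|\xi|^2\in\supp\varphi\}$. Moreover,
\begin{align}
\alpha_0(0,\xi)&=\varphi(|\xi|^2)\int_\T b(x,\xi)\,dx&&\text{if }\ell=0,\label{eq:amp0}\\
\alpha_0(s,\xi)&=\varphi(|\xi|^2)\,c_\ell&&\text{if }b=1\text{ and }2s\xi=-\ell.\label{eq:amp1}
\end{align}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R^d)$ equal one on a large ball. Then $(1-\chi)\varphi(P)\one_\F=O(h^\infty)$ in Hilbert--Schmidt norm. The left symbol of $\chi\varphi(P)$ has an expansion in powers of $h$ with compactly supported terms, the first being $\chi(x)\varphi(|\xi|^2)$. For $\psi=(x-y)\cdot\xi-s|\xi|^2$ we have
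\[
(ih\partial_s-P)\big(e^{i\psi/h}u\big)=h\,e^{i\psi/h}\big(i\partial_s-2\xi\cdot D_A-hH\big)u .
\]
Solve the transport equations $(i\partial_s-2\xi\cdot D_A)u_j=Hu_{j-1}$, with $u_{-1}=0$, taking the terms of that expansion as initial data. The solutions $u_j(s,x,\xi)$ are compactly supported in $(x,\xi)$. Let $u\sim\sum h^ju_j$. By Duhamel's formula, $e^{-isP/h}\varphi(P)\one_\F$ has the kernel
\[
(2\pi h)^{-d}\,\one_\F(y)\int e^{i\psi/h}u(s,x,\xi;h)\,d\xi,
\]
up to $O(h^\infty)$ in Hilbert--Schmidt norm. The leading amplitude is
\[
u_0=\chi(x-2s\xi)\,\varphi(|\xi|^2)\exp\Big(2i\int_0^s\xi\cdot A(x-2r\xi)\,dr\Big).
\]
Applying $\Op(b)\widetilde\varphi(P)$ preserves this form and multiplies $u_0$ by $b(x,\xi)$. Now \eqref{eq:w} gives the stated formula, with
\[
\alpha_0=\frac{\varphi(|\xi|^2)}{|\F|}\int_\F b(x,\xi)\exp\Big(iA_0(\ell)\cdot x+2i\int_0^s\xi\cdot A(x-\ell-2r\xi)\,dr\Big)dx .
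\]
This proves \eqref{eq:amp0}. If $2s\xi=-\ell$, the exponent is $i$ times
\[
\tfrac12B_0(\ell,x)-\tfrac12B_0(x,\ell)-\int_0^1\ell\cdot a(x+r\ell)\,dr=-\Phi_\ell(x),
\]
which proves \eqref{eq:amp1}.
\end{proof}

\subsection{Long times}

By \eqref{eq:flow}, there is $C_0>0$ such that $|X_qp|\le C_0h$ on $\{q\le3\}$ for small $h$. We fix $\delta=1/(4C_0)$.

\begin{lemma}\label{lem:long}
There is $L>|\ell|$ such that $w_{\ell,b}(s)=O(h^\infty)$ uniformly for $L\le|s|\le\delta/h$.
\end{lemma}

\begin{proof}
By (a), for $R$ large we may insert $\one_{|x|\le R}$ on both sides of $e^{-isP/h}\varphi(P)$ in \eqref{eq:w}, with an error $O(h^\infty)$. It therefore suffices to prove
\begin{equation}\label{eq:noreturn}
\big\|\one_{|x|\le R}\,e^{-isP/h}\varphi(P)\,\one_{|x|\le R}\big\|=O(h^\infty),\qquad 8(R+2)\le s\le\delta/h .
\end{equation}
Negative times follow by taking adjoints.

By (a) and a partition of unity, we need only consider $u(s)=e^{-isP/h}b_0^wf$ with $\|f\|\le1$, where $b_0\in S_c$ is supported in
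\[
\{|x|\le R+1,\ \ p\cdot n\ge\tfrac12,\ \ |p|^2\le2\}
\]
for some unit vector $n$. Choose smooth non-decreasing functions $\theta_j$, $j\ge0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\frac19,\infty)$, with $\theta_j=1$ near $\supp\theta_{j+1}$. Put
\[
g_j=\theta_j\big(p\cdot n+C_0hs-\tfrac38\big)\,\theta_j\big(x\cdot n-\tfrac s4+R+2\big)\,\theta_j(3-q),\qquad r_j=1-g_j .
\]
The symbols $g_j$ belong to $S_c$ uniformly in $s$.

Let $0\le s\le\delta/h$. On $\supp g_j$ we have $p\cdot n\ge\frac18$. By \eqref{eq:flow}, the argument of each factor is then non-decreasing along $\partial_s+X_q$. Hence
\[
(\partial_s+X_q)\,r_j^2\le0 .
\]
Moreover $r_{j+1}=1$ near $\supp r_j$. In the quadratic form of any symbol supported in $\supp r_j$, we may thus replace $u$ by $r_{j+1}^wu$, with an error $O(h^\infty)$. Facts (b) and (c) give
\[
\frac d{ds}\big\langle(r_j^2)^wu,u\big\rangle\le C_jh^2\|r_{j+1}^wu\|^2+O(h^\infty).
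\]
In the same way, the composition formula gives
\[
\|r_j^wu\|^2\le\big\langle(r_j^2)^wu,u\big\rangle+C_jh^2\|r_{j+1}^wu\|^2+O(h^\infty).
\]
At $s=0$ the symbol $r_j$ vanishes near $\supp b_0$. Let $M_j$ be the supremum of $\|r_j^wu(s)\|^2$ over $[0,\delta/h]$. Integrating in $s$, we obtain
\[
M_j\le C_j'\,h\,M_{j+1}+O(h^\infty).
\]
Each $M_j$ is bounded, so $M_0=O(h^\infty)$. Thus $u=g_0^wu+O(h^\infty)$. For $s\ge8(R+2)$ the symbol $g_0$ is supported in $\{x\cdot n\ge R+2\}$, and \eqref{eq:noreturn} follows.
\end{proof}

\section{Energy windows of fixed size}\label{sec:windows}

From now on $0\le\varphi\le1$ and $\varphi=1$ near $1$. For $K>0$ we write
\[
\Pi_K=\one_{|H-\lambda^2|\le K},\qquad\langle b\rangle=\int_\T\int_{\mathbb S^{d-1}}b(x,p)\,dp\,dx .
\]
Our Fourier transform is $\widehat f(t)=\int f(E)e^{-itE}dE$.

\begin{lemma}\label{lem:weyl}
If $f$ is a Schwartz function with $\supp\widehat f\subset(-\delta,\delta)$, then
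\begin{equation}\label{eq:weyl}
\tau\big(\Op(b)\varphi(P)f(H-\lambda^2)\big)=\lambda^{d-2}\Big(\frac{\widehat f(0)\,\langle b\rangle}{2(2\pi)^d}+O(h)\Big).
\end{equation}
Consequently, for every $K$ there is $C_K$, independent of $b$, such that
\begin{equation}\label{eq:window}
\limsup_{\lambda\to\infty}\ \lambda^{2-d}\,\|\Op(b)\Pi_K\|_2^2\le C_K\,\langle|b|^2\rangle .
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:weyl} equals
\[
\frac h{2\pi}\int\widehat f(-hs)\,e^{is/h}\,w_{0,b}(s)\,ds .
\]
By Lemma \ref{lem:long} we may insert a compactly supported cutoff equal to one on $[-L,L]$. Lemma \ref{lem:short} then gives an oscillatory integral with phase $s(1-|\xi|^2)$. Stationary phase in the variables $(s,|\xi|^2)$, together with \eqref{eq:amp0}, yields \eqref{eq:weyl}.

For \eqref{eq:window}, choose such an $f$ with $f\ge\one_{[-K,K]}$ on $\R$. For small $h$,
\[
\|\Op(b)\Pi_K\|_2^2\le\tau\big(\Op(b)^*\Op(b)\,\varphi(P)f(H-\lambda^2)\big).
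\]
Since $\Op(b)^*\Op(b)=\Op(|b|^2)+O(h)$, it remains to apply \eqref{eq:weyl} to the symbols $|b|^2$ and $1$.
\end{proof}

The case $b=1$ gives
\begin{equation}\label{eq:unit}
N_0(E+1)-N_0(E)\le C(1+|E|)^{\frac{d-2}2}\qquad\text{for all }E\in\R .
\end{equation}
Fix a real even Schwartz function $\rho$ such that $\widehat\rho=1$ near $0$ and $\supp\widehat\rho\subset(-\delta,\delta)$. Set
\[
G(E)=\int_E^\infty\rho,\qquad f_0=\one_{(-\infty,0]}-G .
\]
The function $f_0$ is bounded and rapidly decreasing. Away from the origin it is continuous and odd. We split
\begin{equation}\label{eq:split}
N_\ell(\lambda^2)=\tau\big(T_\ell G(H-\lambda^2)\big)+\tau\big(T_\ell f_0(H-\lambda^2)\big).
\end{equation}

\begin{lemma}\label{lem:smooth}
For central $\ell\ne0$, the first term on the right of \eqref{eq:split} equals the main term of \eqref{eq:main}, up to $O(\lambda^{(d-3)/2})$.
\end{lemma}

\begin{proof}
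By \eqref{eq:unit}, $\|(1-\varphi(P))f_0(H-\lambda^2)\|_1=O(h^\infty)$. For small $h$, the operator $(1-\varphi(P))\one_{P\le1}$ equals $\varphi_0(P)$ for a fixed $\varphi_0\in C_c^\infty(\R)$. Since $\ell\ne0$, the kernel bound in (a) gives $\tau(T_\ell\varphi_0(P))=O(h^\infty)$. We may therefore replace $G(H-\lambda^2)$ by $\varphi(P)G(H-\lambda^2)$. Fourier inversion gives
\[
\tau\big(T_\ell\varphi(P)G(H-\lambda^2)\big)=\frac{w_{\ell,1}(0)}2+\frac1{2\pi i}\,\mathrm{p.v.}\!\int\frac{\widehat\rho(hs)}s\,e^{is/h}\,w_{\ell,1}(s)\,ds .
\]
For $|s|\le|\ell|/4$, the phase in Lemma \ref{lem:short} has no critical point on the support of the amplitude, so $w_{\ell,1}(s)=O(h^\infty)$. The same holds for $w_{\ell,1}'(s)$, as one sees by replacing $\varphi(r)$ with $r\varphi(r)$. Using also Lemma \ref{lem:long}, we are left, modulo $O(h^\infty)$, with
\[
\frac{(2\pi h)^{-d}}{2\pi i}\iint e^{i(s(1-|\xi|^2)-\ell\cdot\xi)/h}\,\frac{\theta(s)}s\,\alpha(s,\xi;h)\,d\xi\,ds,
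\]
where $\theta\in C_c^\infty(\R\setminus\{0\})$ equals one for $|\ell|/4\le|s|\le L$.

The phase has the two critical points $(s,\xi)=\pm(|\ell|/2,-\ell/|\ell|)$, with values $\pm|\ell|$. At these points the Hessian has determinant of modulus $4|\ell|^{d-1}$ and signature $\mp(d-1)$. Also $\alpha_0=c_\ell$ there, by \eqref{eq:amp1}. Stationary phase gives
\[
\frac{(2\pi h)^{-\frac{d-1}2}\,c_\ell}{2\pi i\,|\ell|^{\frac{d+1}2}}\sum_\pm\pm\, e^{\pm i(\lambda|\ell|-(d-1)\pi/4)}+O\big(h^{-\frac{d-3}2}\big),
\]
which is the claim.
\end{proof}

By \eqref{eq:unit}, the second term on the right of \eqref{eq:split} is $O(\lambda^{d-2})$. This proves Proposition \ref{prop:main} when $d=2$ and $V$ is smooth.

\section{Normal form reduction in dimension three}\label{sec:normal}

Let $d=3$. We must show that the second term in \eqref{eq:split} is $o(\lambda)$. Since the dimension is odd, there is a unit vector $e$ with $B_0(e,\cdot)=0$. No rationality of $e$ is needed in this section. The normalized velocity along $e$ and its time evolution are
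\[
v=h\,e\cdot D_A=(e\cdot p)^w,\qquad v(t)=e^{itH}ve^{-itH}.
\]
We fix $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$. Recall that $\|\Pi_K\|_2=O(\lambda^{1/2})$, and that $\Pi_K=\varphi(P)\Pi_K$ for small $h$.

\subsection{Averaging the Lorentz force}

\begin{lemma}\label{lem:average}
For every $K>0$,
\[
\sup_{t\in\R}\ \frac{\|(v(t)-v)\Pi_K\|_2}{1+|t|}=o(\lambda^{1/2}).
\]
\end{lemma}

\begin{proof}
A direct computation gives
\[
i[H,v]=\big(2B(x)(e,p)\big)^w-h\,e\cdot\nabla V .
\]
Let $\kappa(x,p)=2\zeta(p)B(x)(e,p)$, where $\zeta\in C_c^\infty(\R^3)$ equals one for $|p|\le2$. By the choice of $e$, this function has zero mean in $x$. Write it as $\sum_{n\ne0}\kappa_n(p)e^{in\cdot x}$, with $n$ in the dual lattice, and put
\[
b(x,p)=\sum_{0<|n|\le M}\kappa_n(p)\,\frac{1-\chi(n\cdot p/\eta)}{2i\,n\cdot p}\,e^{in\cdot x},\qquad r=\kappa-2p\cdot\nabla_xb .
\]
Each circle $\{n\cdot p=0\}$ has measure zero in $\mathbb S^2$. Given $\varepsilon>0$, we can therefore choose $M$ large and then $\eta$ small so that $\langle|r|^2\rangle\le\varepsilon^2$.

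Set $\widetilde v=v-h\Op(b)$. By (b) and \eqref{eq:flow},
\[
i[H,h\Op(b)]=\Op(2p\cdot\nabla_xb)+O(h).
\]
Hence $i[H,\widetilde v]\Pi_K=\Op(r)\Pi_K+O(h)\Pi_K$. By \eqref{eq:window}, the $\|\cdot\|_2$-norm of this operator is at most $(C_K^{1/2}\varepsilon+o(1))\lambda^{1/2}$. The unitaries $e^{itH}$ belong to $\M$ and commute with $\Pi_K$. Integrating in time, we get
\[
\|(v(t)-v)\Pi_K\|_2\le|t|\big(C_K^{1/2}\varepsilon+o(1)\big)\lambda^{1/2}+2h\|\Op(b)\|\,\|\Pi_K\|_2,
\]
where $o(1)$ does not depend on $t$. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The commutator argument}

\begin{proposition}\label{prop:flat}
For every central $\ell$, including $\ell=0$, and every $f\in C_c^\infty(\R)$,
\[
\tau\big(T_\ell f'(H-\lambda^2)\big)=o(\lambda).
\]
\end{proposition}

\begin{proof}
We may assume that $f$ is real. For a function $g$ write $g_\lambda=g(H-\lambda^2)$, and for an operator $X$ write $\partial X=i[X,e\cdot x]$. If $g\in C_c^\infty$, then $g_\lambda$ preserves the Schwartz space and $\partial g_\lambda\in\M$, by the functional calculus at fixed $h$.

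\emph{Step 1: computation of $\partial f_\lambda$.} Since $i[H,e\cdot x]=2\lambda v$, we have on Schwartz functions
\[
[e^{itH},e\cdot x]=2\lambda\int_0^tv(r)\,dr\ e^{itH}.
\]
Let $g,\widetilde g\in C_c^\infty((-K,K))$ be real. By Fourier inversion,
\[
(\partial g_\lambda-2\lambda v\,g'_\lambda)\,\widetilde g_\lambda=\frac{i\lambda}\pi\int\widehat g(t)\int_0^t(v(r)-v)\Pi_K\,dr\ e^{it(H-\lambda^2)}\,\widetilde g_\lambda\,dt .
\]
As $\|\widetilde g_\lambda\|_2=O(\lambda^{1/2})$ and $\widehat g$ decays rapidly, Lemma \ref{lem:average} gives
\begin{equation}\label{eq:derivative}
\|(\partial g_\lambda-2\lambda v\,g'_\lambda)\,\widetilde g_\lambda\|_1=o(\lambda^2).
\end{equation}
Choose a real $\widetilde f\in C_c^\infty$ equal to one near $\supp f$. Then
\[
\partial f_\lambda=(\partial f_\lambda)\widetilde f_\lambda+\big((\partial\widetilde f_\lambda)f_\lambda\big)^* .
\]
Apply \eqref{eq:derivative} to both terms, using $f'\widetilde f=f'$ and $\widetilde f'f=0$. We obtain
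\begin{equation}\label{eq:derivative2}
\|\partial f_\lambda-2\lambda v\,f'_\lambda\|_1=o(\lambda^2).
\end{equation}

\emph{Step 2: non-zero velocities.} Fix $\eta>0$ and put
\[
\beta(r)=\frac{1-\chi(r/\eta)}r,\qquad Q=\Op\big(\beta(e\cdot p)\big),\qquad X=T_\ell Qf_\lambda .
\]
The operator $\one_\F X\one_\F$ is of trace class, and $e\cdot x$ is bounded on $\F$. The trace of their commutator vanishes, so $\tau(\partial X)=0$. On the other hand,
\[
\partial T_\ell=-i(e\cdot\ell)T_\ell,\qquad\partial Q=h\Op\big(\beta'(e\cdot p)\big),\qquad\|f_\lambda\|_1=O(\lambda).
\]
The Leibniz rule therefore gives $\tau(T_\ell Q\,\partial f_\lambda)=O(\lambda)$. By \eqref{eq:derivative2},
\[
\tau(T_\ell Qv\,f'_\lambda)=o(\lambda).
\]
Let $\chi_\eta(p)=\chi(e\cdot p/\eta)$. Since $Qv\varphi(P)=(1-\Op(\chi_\eta))\varphi(P)+O(h)$, it follows that
\[
\tau(T_\ell f'_\lambda)=\tau\big(T_\ell\Op(\chi_\eta)f'_\lambda\big)+o(\lambda).
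\]

\emph{Step 3: small velocities.} We have $\langle\chi_\eta^2\rangle\le C\eta$. By \eqref{eq:window}, the modulus of the last trace is at most
\[
\|\Op(\chi_\eta)\Pi_K\|_2\,\|f'_\lambda\|_2\le\big(C\eta^{1/2}+o(1)\big)\lambda,
\]
with $C$ independent of $\eta$. Let $\lambda\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{corollary}\label{cor:3d}
For every $\varepsilon>0$ and every central $\ell$,
\begin{gather}
N_0(\lambda^2+\varepsilon)-N_0(\lambda^2-\varepsilon)=\frac{\varepsilon\lambda}{2\pi^2}+o(\lambda),\label{eq:dos}\\
\tau\big(T_\ell f_0(H-\lambda^2)\big)=o(\lambda).\label{eq:rest}
\end{gather}
\end{corollary}

\begin{proof}
Consider the measures $\nu_{\ell,\lambda}=\lambda^{-1}dN_\ell(\lambda^2+\cdot)$ on $\R$. By \eqref{eq:unit}, for $\lambda\ge1$,
\[
|\nu_{\ell,\lambda}|\le\nu_{0,\lambda},\qquad\nu_{0,\lambda}([j,j+1])\le C(1+|j|)^{1/2}.
\]
Any sequence $\lambda\to\infty$ thus has a subsequence along which $\nu_{\ell,\lambda}$ and $\nu_{0,\lambda}$ converge against all continuous rapidly decreasing functions. By Proposition \ref{prop:flat}, both limits have zero derivative. They are constant multiples of the Lebesgue measure.

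For $\ell=0$, formula \eqref{eq:weyl} identifies the constant as $1/(4\pi^2)$, which proves \eqref{eq:dos}. In particular no mass accumulates at the origin, so we may also pass to the limit in $\int f_0\,d\nu_{\ell,\lambda}$. The limit is a multiple of $\int f_0=0$. This proves \eqref{eq:rest}.
\end{proof}

Together, \eqref{eq:split}, Lemma \ref{lem:smooth} and \eqref{eq:rest} prove Proposition \ref{prop:main} when $d=3$ and $V$ is smooth.

\section{From smooth to continuous electric potentials}\label{sec:rough}

\begin{proof}[End of the proof of Proposition \ref{prop:main}]
Let $V$ be continuous and let $\varepsilon>0$. Choose a smooth real periodic $\widetilde V$ with $|V-\widetilde V|\le\varepsilon$. Denote the corresponding operator and counting functions by $\widetilde H$ and $\widetilde N_\ell$.

Let $p_1,p_2\in\M$ be projections such that $p_2$ is injective on the range of $p_1$. The polar decomposition of $p_2p_1$ gives $U\in\M$ with $U^*U=p_1$ and $UU^*\le p_2$. Hence $\tau(Zp_1)\le\tau(Zp_2)$ for every $Z\ge0$ in the centre of $\M$. Comparing the quadratic forms of $H$ and $\widetilde H$, we can apply this twice to get
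\[
\tau\big(Z\one_{\widetilde H\le E-\varepsilon}\big)\le\tau\big(Z\one_{H\le E}\big)\le\tau\big(Z\one_{\widetilde H\le E+\varepsilon}\big).
\]
Taking $Z=1$, $Z=1+\operatorname{Re}T_\ell$ and $Z=1+\operatorname{Im}T_\ell$ yields
\[
|N_\ell(E)-\widetilde N_\ell(E)|\le6\big(\widetilde N_0(E+\varepsilon)-\widetilde N_0(E-\varepsilon)\big).
\]
Let $E=\lambda^2$. For $d=2$ the right side is $O(1)$ by \eqref{eq:unit}. For $d=3$ it is at most $(\varepsilon+o(1))\lambda$ by \eqref{eq:dos}. The main term of \eqref{eq:main} does not depend on the electric potential, and $\varepsilon$ is arbitrary. Hence \eqref{eq:main} holds for $V$.
\end{proof}

\section{Optimality}\label{sec:optimal}

\subsection{Reduction to a one-dimensional model}

In the setting of Theorem \ref{thm:optimal}, let $U(y)=\int_0^yB_{12}$. In the gauge $A=(-U(x_2),0)$, the Fourier transform in $x_1$ decomposes $H$ into the operators
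\[
H(k)=-\partial_y^2+(k+U(y))^2\quad\text{on }L^2(\R),\qquad k\in\R .
\]
They have compact resolvent, and their eigenvalues are continuous and $\omega$-periodic in $k$. Thus $\sigma(H)=\bigcup_k\sigma(H(k))$. Define the action
\[
I(\lambda,k)=\int_\R\big(\lambda^2-(k+U(y))^2\big)_+^{1/2}\,dy .
\]
We need the Bohr--Sommerfeld rule in the following form.

\begin{lemma}\label{lem:BS}
Assume that $U'>0$. If $\lambda_n\to\infty$ and $\lambda_n^2\in\sigma(H(k_n))$, then the distance from $I(\lambda_n,k_n)$ to $\frac\pi2+\pi\Z$ tends to zero.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:optimal} from Lemma \ref{lem:BS}]
Sufficiency is Theorem \ref{thm:general}. Conversely, suppose that \eqref{eq:bad} has a solution $t$ for the central vector $\ell=(2\pi/\omega,0)$. By the proof of Theorem \ref{thm:2d}(i), the field does not vanish, so $U'>0$. By \eqref{eq:dPhi}, $\Phi_\ell+|\ell|U(x_2)$ is constant. Therefore
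\[
(U^{-1})'(u)=\sum_{j\in\Z}\gamma_je^{ij|\ell|u},\qquad\gamma_0=1,\quad|\gamma_j|=|c_{j\ell}|,
\]
and the $\gamma_j$ decay rapidly. The change of variable $u=U(y)$ gives
\[
I(\lambda,k)=\frac{\pi\lambda^2}2+\pi\lambda\sum_{j\ne0}\gamma_j\,e^{-ij|\ell|k}\,\frac{J_1(|j||\ell|\lambda)}{|j||\ell|}.
\]
Here $J_1(r)=(2/\pi r)^{1/2}\sin(r-\pi/4)+O(r^{-3/2})$ is the Bessel function.

Let $\lambda_n^2$ be an even integer nearest to $(t+2\pi n)^2/|\ell|^2$. Then $\lambda_n|\ell|=t+2\pi n+O(\lambda_n^{-1})$. By \eqref{eq:bad}, we have $|\sin(j|\ell|\lambda_n-\pi/4)|\le Cj/\lambda_n$ whenever $j\ge1$ and $\gamma_j\ne0$. Consequently
\[
I(\lambda_n,k)=\frac{\pi\lambda_n^2}2+O(\lambda_n^{-1/2})\in\pi\Z+o(1),
\]
uniformly in $k$. By Lemma \ref{lem:BS}, $\lambda_n^2\notin\sigma(H)$ for large $n$. Since $\sigma(H)$ is unbounded above, there are infinitely many gaps.

For an example, define $U$ by $U^{-1}(u)=u+\varepsilon\sin u$ with $0<\varepsilon<1$. The field $U'$ is analytic, non-constant and $2\pi$-periodic, with mean one. Here $\gamma_j=0$ for $|j|\ge2$, so $t=\pi/4$ solves \eqref{eq:bad} and the preceding argument applies.
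\end{proof}

\subsection{The quantization rule}

\begin{proof}[Proof of Lemma \ref{lem:BS}]
We drop the index $n$. A real eigenfunction $f$ satisfies $f''+Wf=0$, where $W=\lambda^2-(k+U)^2$. The function $W$ has exactly two zeros $y_-<y_+$, and $|W'(y_\pm)|\asymp\lambda$. Between them $W\asymp\lambda r$, where $r$ is the distance to $\{y_-,y_+\}$. On $[y_--1,y_++1]$ we have $|W'|+|W''|\le C\lambda$. All constants are independent of $k$.

Near $y_\pm$ use the variable $z=\pm|W'(y_\pm)|^{1/3}(y_\pm-y)$. For bounded $z$ the equation becomes $f_{zz}+(z+O(\lambda^{-1/3}))f=0$. On $\{z<0\}$ the function $f^2$ is convex and integrable, hence monotone. Normalize the Cauchy data of $f$ at $z=0$. Every $C^1_{\rm loc}$ limit is then a non-zero solution of $f_{zz}+zf=0$ that is bounded for $z<0$. It is therefore a multiple of
\[
\mathrm{Ai}(-z)=\pi^{-1/2}z^{-1/4}\Big(\sin\big(\tfrac23z^{3/2}+\tfrac\pi4\big)+O(z^{-3/2})\Big),\qquad z\to+\infty .
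\]

Fix a large $M$ and consider the interval between the two points where $z=M$. On it, the Liouville--Green theorem \cite[Chapter 6, \S2]{Ol74} approximates $f$ by a multiple of $W^{-1/4}\sin(\int_{y_-}^y\sqrt W+\theta)$ for some constant $\theta$, with the corresponding approximation of $f'$. Relative to the amplitude, the error is bounded by a constant times
\[
\int\Big(\frac{|W''|}{W^{3/2}}+\frac{W'^2}{W^{5/2}}\Big)dy\le C\lambda^{-1/2}\int_{cM\lambda^{-1/3}}^\infty\big(r^{-3/2}+r^{-5/2}\big)dr\le CM^{-3/2}+o(1).
\]
We match with the Airy function at both ends. Modulo $\pi$, and up to $O(M^{-3/2})+o(1)$, this gives $\theta=\pi/4$ and $I(\lambda,k)+\theta=-\pi/4$. Let $\lambda\to\infty$ and then $M\to\infty$.
\end{proof}

\end{document}
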